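# Optimal Quantum-Inspired Algorithms for Singular Value Transformation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jethwani, Le Gall and Singh (MFCS 2020) gave classical algorithms that apply a singular value transformation of a matrix $A$ to a vector, given sampling access to both. We improve these algorithms in the same input model and prove matching lower bounds. Let $F=\|A\|_F$. For a $\Lambda$-Lipschitz function and nonzero singular values at least $\sigma\ge\epsilon/\Lambda$, estimating a coordinate to error $\epsilon$ has complexity $\tilde\Theta(\Lambda^2F^4/(\sigma^2\epsilon^2))$. For a bounded polynomial of degree $d\ge\log^4F$, the complexity is $\tilde\Theta(d^4F^4+d^4F^2/\epsilon^2)$ for estimating a coordinate, $\tilde\Theta(d^4F^4/\epsilon^2)$ for approximating the whole vector, and $\tilde\Theta(d^4F^4/\epsilon)$ for sampling from an output of constant norm. The best previous upper bound for polynomials was $\tilde O(d^{11}F^4/\epsilon^2)$. A lower bound quartic in $F$ was known only for sampling, at fixed accuracy and condition number.

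## 1 Introduction

**Background.** Quantum singular value transformation [CGJ19, GSLW19] underlies most quantum algorithms for linear algebra. Tang [Tan19] discovered that some of these algorithms can be simulated classically with polynomial overhead, if the input supports $\ell^2$-norm sampling. Jethwani, Le Gall and Singh [JLS20] and, independently, Chia et al. [CGL+22] extended this to general singular value transformations. The size of the overhead determines how much quantum advantage remains, and it is the subject of this paper.

**Singular value transformation.** Let $A=\sum_i\sigma_iu_iv_i^*\in\mathbb C^{m\times n}$ be a singular value decomposition, let $b\in\mathbb C^m$ be a unit vector, and let $f(0)=0$. We study the vector
$$y=\Phi_f(A^*)b=\sum_if(\sigma_i)\,v_iu_i^*b$$
through three tasks.

- *Estimation:* given $j$, compute $y_j$ to additive error $\epsilon$.
- *Approximation:* compute a sparse $x$ with $\|A^*x-y\|\le\epsilon$.
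- *Sampling:* given the promise $\|y\|\ge\nu$, output an index whose law is within total variation distance $\epsilon$ of $\mathcal P_y(j)=|y_j|^2/\|y\|^2$.

Suppose that $\|A\|=1$ and that $A$ has condition number $\kappa$. The main theorem of [JLS20] solves estimation in time $\tilde O(F^{12}\kappa^{12}\Lambda^6/\epsilon^6)$. Here $\Lambda=\max|f'|+\kappa\max|f|$, with maxima taken over an interval around the nonzero singular values. For a polynomial of degree $d$ bounded by 1 on $[-1,1]$, approximation takes time $\tilde O(d^{22}F^6/\epsilon^6)$ by [CGL+22]. Bakshi and Tang [BT24] reduced this to $\tilde O(d^{11}F^4/\epsilon^2)$, after linear-time preprocessing.

**Our results.** The formal statements are in Section 3.

**Theorem 1 (Informal Version).** *Let $f$ be $\Lambda$-Lipschitz, and let $\sigma$ be the larger of $\epsilon/\Lambda$ and the least nonzero singular value of $A$. Estimation and approximation take time $\tilde O(\Lambda^2F^4/(\sigma^2\epsilon^2))$.*

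In the setting of [JLS20], $f$ agrees on the singular values with an $O(\Lambda)$-Lipschitz function. Their bound thus becomes $\tilde O(F^4\kappa^2\Lambda^2/\epsilon^2)$. With no assumption on the singular values, we obtain $\tilde O((\Lambda F/\epsilon)^4)$.

**Theorem 2 (Informal Version).** *For a bounded odd polynomial of degree $d$ and $\|A\|\le1$, the three tasks take time*
$$\tilde O\Big(d^4F^4+\frac{d^4F^2}{\epsilon^2}\Big),\qquad \tilde O\Big(\frac{d^4F^4}{\epsilon^2}\Big),\qquad \tilde O\Big(\frac{d^4F^4}{\epsilon\nu^2}\Big),$$
*respectively. Similar bounds hold for general smooth functions.*

For estimation, the factors $F^4$ and $1/\epsilon^2$ no longer multiply. If $\|A\|\le1/2$, the bound improves to $\tilde O((dF)^4+(dF/\epsilon)^2)$. The quantum cost in this case is $\tilde O(dF/\epsilon)$ (see [BT24]), so the gap is at most quadratic once $\epsilon\le1/(dF)$.

**Theorem 3 (Informal Version).** *The bounds above are optimal up to polylogarithmic factors, for constant $\nu$ and $d\ge\log^4F$.*

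In particular, worst-case classical sampling cannot match the polylogarithmic dependence on $1/\epsilon$ of the quantum algorithms, a possibility left open in [JLS20]. We do not determine the optimal dependence on $\nu$, the optimal sampling bound for Lipschitz functions, or the complexity at smaller degrees.

**Overview of our approach.** We do not build a fixed sketch of $A$. We simulate the evolution $e^{itH}$, where $H$ is the Hermitian dilation of $A$, and replace every product with $H$ by a fresh, sparse, unbiased estimate. The errors form a martingale and are propagated almost unitarily, so only their variances add.

Two ideas make this efficient. First, a rejection sampler that repeatedly doubles its sample size produces each estimate in time $\tilde O(F^2)$. Second, we treat each dyadic range of singular values separately and use a filter that vanishes at zero. The filter lets the simulation discard old samples, which keeps the estimates cheap over long evolutions.

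The lower bound for estimation hides a sign at the end of a chain of weakly spiked random matrices. The posterior distribution of the spikes is an Ising model. We show that it stays at high temperature under adaptive queries, so its correlations decay along the chain.

**Related work.** Stochastic iterations with row and column samples were used for linear systems in [GST22, SM22, CKR+25], and unbiased sparsification of iterates in [LW17]. Our sampler refines the rejection sampler of [Tan19]. We also use Huber's estimator of a success probability [Hub17], and random termination in the spirit of [RG15].

Mande and Shao [MS24] proved lower bounds quadratic in $F$. Chakrabarti, Herman, Kim and Ozgul [CHKO26] recently proved an $\Omega(F^4/\log F)$ bound for sampling at fixed accuracy and condition number, and note that their results do not cover scalar estimation. Our first hard family, like theirs, combines entries of known magnitude with a Hadamard transform of hidden signs. Appendix A uses the Gaussian decomposition of an Ising model as in [BB19].

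## 2 Preliminaries

### 2.1 Notations and conventions

We write $A_i$ for the $i$-th row of $A$, and $F$ for a known upper bound on $\|A\|_F$. The letters $c$ and $C$ denote small and large absolute constants. The notations $\tilde O,\tilde\Omega$ hide polylogarithmic factors in the parameters other than $m,n$. Arithmetic is exact, and evaluating $f$ costs one operation.

We extend $f$ to an odd function, identify $b$ with $(b,0)\in\mathbb C^{m+n}$, and put
$$H=\begin{pmatrix}0&A\\A^*&0\end{pmatrix},\qquad\text{so that}\qquad \|H\|\le F,\quad f(H)b=(0,y).$$

Estimation and approximation must succeed with probability $2/3$. For sampling, the law of the output is taken over all the random choices of the algorithm. Bounds in the three theorems are worst-case bounds.

### 2.2 Sampling access and lists

We use the input model of [JLS20]. We can read entries, row norms and $\|A\|_F$, sample a row $i$ with probability $p_i=\|A_i\|^2/\|A\|_F^2$, and sample from $\mathcal P_{A_i}$. We can also read and sample $b$. Each operation has unit cost; the usual data structure adds a factor $\mathrm{polylog}(mn)$. Our algorithms never sample within a column.

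A *list* is a sum $x=\sum_ac_ae_{i_a}$ stored term by term, with repeated indices allowed. Its *weight* is
$$R(x)=\sum_a|c_a|\,\|A_{i_a}\|\ \ge\ \|A^*x\|.$$
Prefix sums let us append a term, or draw a term in proportion to its weight, in logarithmic time.

### 2.3 Smooth functions

**Definition.** A function $g:\mathbb R\to\mathbb C$ is *$T$-smooth* if $|g^{(k)}(x)|\le T^k(k!)^2$ for all $k\ge0$ and all $x$. For $\sigma\ge1/T$, it has *type $(T,\sigma)$* if in addition $|g^{(k)}(x)|\le\sigma^{-k}(k!)^2$ for $|x|\le\sigma$.

Every $T$-smooth function has type $(T,1/T)$. By Leibniz's rule, a $T$-smooth function times a $T'$-smooth function is $(T+T')$-smooth.

Fix an even, nonnegative, $O(1)$-smooth function $\varphi$ supported in $[-1,1]$ with $\sum_k\varphi(x-k)=1$. The standard construction from $e^{-1/(1-x^2)}$ gives one. Put $\chi(x)=\sum_{|k|\le2}\varphi(2x-k)$. This function equals 1 on $[-1,1]$ and vanishes outside $(-3/2,3/2)$.

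Suppose $A$ has no singular value in $(0,\sigma)$, where $\sigma\ge1/T$. Multiplying an odd $T$-smooth $f$ by $1-\chi(2x/\sigma)$ does not change $y$, and gives a function of type $(O(T),\sigma/2)$.

For an odd $\Lambda$-Lipschitz $f$, put $f_S(x)=\sum_kf(k/S)\varphi(Sx-k)$. This function is odd. Subtracting $f(x)$ from each coefficient shows that
$$|f_S-f|\le\Lambda/S,\qquad |f_S^{(j)}|\le(\Lambda/S)(CS)^j(j!)^2\quad(j\ge1).\tag{1}$$

**Lemma 4.** *Let $G$ be $S$-smooth, $S\ge1$, and supported in $[-3,3]$. Let $0<\zeta<1/2$, and let $1/\delta$ and $M\ge CS\log^2(S/\zeta)$ be positive integers. In time $\tilde O(M/\delta)$ we can compute $P(x)=\sum_ta_te^{itx}$, with $t\in\delta\mathbb Z\cap[-M,M]$ and $\sum_t|a_t|=O(S)$, such that $|P-G|,|P'-G'|\le\zeta$ on $[-\pi/\delta,\pi/\delta]$.*

*Proof.* Integration by parts gives $|\hat G(t)|\le6\min_j(S/|t|)^j(j!)^2=O(e^{-c\sqrt{|t|/S}})$. The $2\pi/\delta$-periodic extension of $G$ has Fourier coefficients $\delta\hat G(t)/2\pi$. Their moduli sum to $O(S)$. Their tail beyond $M$, weighted by $1+|t|$, is at most $\zeta/2$.

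Let $P$ be the interpolant at $2M/\delta+1$ equispaced points, computed by the fast Fourier transform. Interpolation moves each tail coefficient to a frequency of smaller modulus, so both errors are at most twice the weighted tail. ∎

## 3 Formal Versions and Proofs of the Main Theorems

**Theorem 1 (Formal Version).** *Let $f$ be $\Lambda$-Lipschitz with $f(0)=0$. Let $\sigma_0\ge0$ be a known lower bound on the nonzero singular values of $A$, and put $\sigma=\max\{\sigma_0,\epsilon/\Lambda\}\le F$. Estimation and approximation take time $\tilde O(\Lambda^2F^4/(\sigma^2\epsilon^2))$. Sampling takes the same time with $\epsilon$ replaced by $\epsilon\nu$ throughout.*

**Theorem 2 (Formal Version).** *Let $0<\epsilon,\nu\le1$.*

*(a) Let $f$ be odd and of type $(T,\sigma)$, with $\sigma\le F$. Put $W=T^2F^4/\sigma^2$. Estimation, approximation and sampling take time, respectively,*
$$\tilde O(W+T^2F^2/\epsilon^2),\qquad\tilde O(W/\epsilon^2),\qquad\tilde O(W/(\epsilon\nu^2)).$$

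*(b) Let $\|A\|\le1\le F$, and let $f$ be an odd polynomial of degree at most $d$ with $|f|\le1$ on $[-1,1]$. The same bounds hold with $W=d^4F^4$ and $T=d^2$. If $\|A\|\le1/2$, they hold with $W=d^4F^4$ and $T=d$.*

**Theorem 3 (Formal Version).** *There are absolute constants $C,\epsilon_0>0$ such that each bound below is, up to polylogarithmic factors, also a query lower bound for some function in the corresponding class. This remains true if the algorithm also has sampling access to $A^*$.*

*(a) The three bounds of Theorem 2(a), for $1/T\le\sigma\le F/C$, $\epsilon\le\epsilon_0$ and $\nu=1/10$. The hard matrices have all singular values at least $\sigma$.*

*(b) The three bounds of Theorem 2(b) with $T=d^2$, for $F\ge C$, $d\ge\log^4F$, $\epsilon\le\epsilon_0$ and $\nu=1/10$.*

*(c) The estimation and approximation bound of Theorem 1, for $\sigma\le F/C$.*

Section 3.1 constructs unbiased products, and Section 3.2 assembles them into the core procedure. Sections 3.3 and 3.4 prove the upper and lower bounds.

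### 3.1 Unbiased products with $A^*$ and $A$

Let $x$ be a list of weight $R>0$, and put $\mu=A^*x$. A *leaf* is the random vector
$$Z=R\,\frac{c_a}{|c_a|}\,\frac{A^*e_{i_a}}{\|A_{i_a}\|},$$
where the term $a$ is drawn in proportion to its weight. Then $\mathbb EZ=\mu$ and $\|Z\|=R$. The mean $Y_q$ of $q$ independent leaves satisfies
$$\mathbb E\|Y_q\|^2=\|\mu\|^2+(R^2-\|\mu\|^2)/q.\tag{2}$$

**Algorithm 1: One trial.** The parameter $Q\ge2$ is a power of two.

1. Draw a leaf $Z$ and an index $J\sim\mathcal P_Z$. Set $\alpha=Z(J)$.
2. For $q=1,2,4,\dots,Q/2$, let $\alpha'$ be coordinate $J$ of the mean of $q$ new leaves. With probability $|\alpha+\alpha'|^2/(2|\alpha|^2+2|\alpha'|^2)$, replace $\alpha$ by $(\alpha+\alpha')/2$ and continue. Otherwise fail.
3. Succeed and output $(J,\alpha)$.

**Lemma 5.** *Repeating Algorithm 1 until it succeeds takes time $\tilde O(Q)$ in expectation, and $\tilde O(kQ)$ except with probability $2^{-k}$. The law of the resulting index is within total variation distance $R^2/(Q\|\mu\|^2)$ of $\mathcal P_\mu$. Within the same time bounds, we can generate a vector $z$ with at most one nonzero entry such that*
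$$\mathbb Ez=\mu,\qquad \mathbb E|z(j)|^2\le2\|\mu\|^2+2R^2/Q\quad\text{for all }j.$$

*Proof.* Let $\mathcal A_q$ be the event that the trial reaches the point where $\alpha$ is a mean of $q$ leaves. We claim that for every function $\psi$,
$$\mathbb E\big[\psi(\alpha)\mathbf 1_{\mathcal A_q,\,J=j}\big]=R^{-2}\,\mathbb E\big[\psi(Y_q(j))\,|Y_q(j)|^2\big].\tag{3}$$
For $q=1$ this is Step 1. If it holds for $q$, the left side for $2q$ equals
$$R^{-2}\,\mathbb E\Big[\psi\Big(\frac{Y+Y'}2\Big)\frac{|Y+Y'|^2\,|Y|^2}{2|Y|^2+2|Y'|^2}\Big],$$
where $Y,Y'$ are independent copies of $Y_q(j)$. Averaging over the exchange of $Y$ and $Y'$ proves (3) for $2q$.

By (2) and (3), the success probability $P$ satisfies
$$\max\{1/Q,\ \|\mu\|^2/R^2\}\le P\le1/Q+\|\mu\|^2/R^2.$$
The expected number of leaves in a trial is $O(\sum_qq\Pr[\mathcal A_q])=O(\log Q+Q\|\mu\|^2/R^2)=O(PQ\log Q)$. Wald's identity gives the expected time. Trials are independent and use at most $Q$ leaves each, so applying Markov's inequality to successive blocks of time gives the tail bound.

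Given success, index $j$ has probability proportional to $|\mu_j|^2+\operatorname{Var}Y_Q(j)$. These variances sum to at most $R^2/Q$, which gives the distance bound.

Finally, run trials until the third success. Let $\Gamma$ be a sum of independent standard exponential variables, one for each trial. Then $\Gamma$ has the gamma distribution with shape 3 and rate $P$, so $\mathbb E[2/\Gamma]=P$ and $\mathbb E[(2/\Gamma)^2]=2P^2$. It is independent of the first output $(J,\alpha)$. Put $z=(2/\Gamma)(R^2/\bar\alpha)e_J$. By (3), $\mathbb Ez=\mu$ and $\mathbb E|z(j)|^2\le2PR^2$. ∎

Now assume $F\ge1$, fix a constant $B\ge1$, and put $K=2B+6$. Call a random vector $w=(x,z)\in\mathbb C^{m+n}$ *admissible* if

- $x$ is a list with $\mathbb ER(x)^2\le KF^2$, and
- $z$ has at most one nonzero entry, and $\mathbb E|z(j)|^2\le K$ for all $j$.

Every admissible $w$ satisfies $\mathbb E\|Hw\|^2\le2KF^2$.

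**Lemma 6.** *Let $v=\sum_sL_sw_s$, where the $w_s$ are admissible and the $L_s$ are fixed with $\sum_s|L_s|\le\ell$, $\ell\ge1$. Suppose $\mathbb E\|Hv\|^2\le B$, and let $\beta\in\{0,1\}$. We can generate an admissible $w$, called a probe, whose conditional mean given the past is $Hv+\beta b$. There are two versions.*

- *A plain probe takes time $\tilde O(\ell^2F^2)$, with a tail bound as in Lemma 5.*
- *A refined probe takes expected time $\tilde O(\ell^4F^2)$, and its error $\xi=w-Hv-\beta b$ satisfies $\mathbb E\xi\xi^*\preceq KI$.*

*Proof.* Write $v=(x,z)$ and $w_s=(x_s,z_s)$. Take a power of two $Q=\tilde O(\ell^2F^2)$ with $Q\ge C\ell^2KF^2\log Q$. We estimate $A^*x$, $\beta b$ and $Az$ with independent randomness.

*The vector $A^*x$.* Use Lemma 5, or output zero if $R(x)=0$. Since $\mathbb ER(x)^2\le\ell^2KF^2\le Q$, each coordinate has second moment at most $2B+2$.

*The vector $\beta b$.* Draw $i\sim\mathcal P_b$ and use $\beta e_i/\bar b_i$. Each coordinate has second moment at most 1, and the mean squared weight is at most $F^2$.

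*The vector $\mu=Az$.* A leaf is now $Z=(\sum_{s'}|L_{s'}|)(L_s/|L_s|)Az_s$, with $s$ drawn in proportion to $|L_s|$. It has mean $\mu$, and each of its coordinates costs one query. Let $\rho_i$ be the conditional second moment of $Z(i)$, and put $\rho=\sum_i\rho_i$. Each $z_s$ has at most one nonzero entry, so
$$\mathbb E\rho_i\le\ell^2K\|A_i\|^2\le\ell^2KF^2p_i.\tag{4}$$
Again let $Y_q$ denote a mean of $q$ new leaves.

The plain version draws $i\sim p$ and uses $e_iY_Q(i)/p_i$. Its mean squared weight is at most $F^2\,\mathbb E[\|\mu\|^2+\rho/Q]\le(B+1)F^2$.

The refined version averages $Q$ independent copies of the following vector $o$. Draw $i\sim p$ and a uniform $U\in[0,1]$. For $q=1,2,4,\dots,Q$, compute
$$\tau_q=\frac1q+\frac{|Y_q(i)|^2}{p_iF^2},$$
and stop with $o=0$ as soon as $\tau_q<U$. If this never happens, put $\tau=\min\{1,\min_q\tau_q\}$ and $o=e_iY_Q(i)/(p_i\tau)$, using new leaves. Given the $\tau_q$, the survival probability is $\tau$, so $o$ is unbiased.

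In this paragraph, condition on the past. Distinguish whether $|Y_q(i)|\ge|\mu_i|/2$. Chebyshev's inequality gives
$$|\mu_i|^2\,\mathbb E[1/\tau_q]\le4p_iF^2+q|\mu_i|^2\Pr\big[|Y_q(i)-\mu_i|>|\mu_i|/2\big]\le4p_iF^2+4\rho_i.$$
Also $1/\tau\le\min\{Q,\,1+\sum_q1/\tau_q\}$ and $|\mu_i|^2\le\rho_i$. Hence
$$\mathbb E|o(i)|^2\le(|\mu_i|^2+\rho_i/Q)\,\mathbb E[1/\tau]/p_i=O(\log Q)\,(F^2+\rho_i/p_i).$$
Moreover,
$$\mathbb ER(o)=\sum_i\|A_i\|\,\mathbb E|Y_Q(i)|\le F(\|\mu\|^2+\rho/Q)^{1/2}.$$
The stage after stage $q$ uses at most $2q$ leaves, and is reached with probability at most $1/q+(\|\mu\|^2+\rho/q)/F^2$.

Now average over the past and use (4). We get $\mathbb E|o(i)|^2\le Q$, hence $\mathbb ER(o)^2\le QF^2$, and one copy takes expected time $\tilde O(\ell^2)$. The average of $Q$ copies therefore has error covariance at most $I$ and mean squared weight at most $(B+2)F^2$.

In both versions, adding the estimate of $\beta b$ gives mean squared weight at most $2(B+2)F^2+2F^2=KF^2$. For the refined probe, the error covariance is at most $2I$ on the first block and $KI$ on the second, and the two blocks are uncorrelated. ∎

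### 3.2 Core procedure

We first treat singular values of order 1. Let $\omega$ be $O(1)$-smooth and supported in $[-3/2,3/2]$. Let $\mathsf c(z)=\sum_{k=0}^Dc_kz^k$ satisfy
$$\Big|\sum_{k\ge l}c_kz^k\Big|\le1\quad\text{for all }l\text{ and all }|z|=1.\tag{5}$$
If $D\ge1$, assume also that $\omega$ vanishes on $[-1/2,1/2]$. Our target is $\mathsf c(e^{iH})\omega(H)b$.

Let $F\ge1$ and $0<\eta\le1/F$, and set $\zeta=\eta^2/(C(D+1))$. Define the filter
$$h(x)=e^{ix}(1-\cos^{2k_0}x)=\sum_{t\in\mathbb Z}h_te^{itx},\qquad k_0=O(\log(1/\zeta)),$$
with $k_0$ chosen so that $|h(x)-e^{ix}|\le\zeta$ for $1/2\le|x|\le3/2$. We have $|h|\le1$, $\sum_t|h_t|\le2$ and $\sum_th_t=0$.

Take a sufficiently large integer $M=O(\log^2(1/\zeta))$ with $M>2k_0$, and put $\delta=1/\lceil M/\zeta\rceil$. Lemma 4, applied to $x\omega(x)$, gives coefficients $a_t$ with $\sum_t|a_t|=O(1)$. The mean value theorem then gives
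$$\Big|\sum_ta_t\frac{e^{itx}-1}x-\omega(x)\Big|=O(\zeta)\qquad(|x|\le F).\tag{6}$$

**Algorithm 2: Computing $v$.** Times $t$ range over $\delta\mathbb Z\cap[-M,M]$. Each round starts from $u_0=0$ and moves outward in both directions.

1. Compute $u_{t\pm\delta}=u_t\pm i\delta w$, where $w$ is a new probe for $Hu_t+b$. Set $v_0=\sum_ta_tu_t$.
2. For $l=1,\dots,D$, compute $u_{t\pm\delta}=u_t\pm i\delta w$, where $w$ is a new probe for $H(u_t+v_{l-1})$. Set $v_l=\sum_th_tu_t$.
3. Output $v=\sum_lc_lv_l$.

Below, running times have exponential tails with plain probes and are expectations with refined probes.

**Proposition 7.** *Algorithm 2 takes time $\tilde O((D+1)^2F^2/\eta^2)$. Its output $v=(x,z)$ satisfies*
$$\|\mathbb Ev-\mathsf c(e^{iH})\omega(H)b\|\le F\eta^2,\qquad \mathbb E\|H(v-\mathbb Ev)\|^2\le F^2\eta^2,$$
*and $\mathbb ER(x)^2=\tilde O((D+1)^2F^2)$. With refined probes, also $\operatorname{Cov}(v)\preceq\eta^2I$. Replacing $h$ by $\bar h$ gives the same statement for $\mathsf c(e^{-iH})$.*

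*Proof.* Put $E_t(x)=(1+i\delta x\operatorname{sgn}t)^{|t|/\delta}$. For $|x|\le F$, telescoping and $M\delta\le\zeta$ give
$$|E_t(x)-e^{itx}|\le\zeta x^2,\qquad|E_t(x)|\le2.$$
Define $\tilde h=\sum_th_tE_t$ and $\tilde\omega=\sum_ta_t(E_t-1)/x$. On $[-F,F]$ we then have $|\tilde h|\le1+1/(D+1)$ and, by (6), $|\tilde\omega-\omega|=O(\zeta F)$.

A polynomial of degree at most $D$ that is bounded by 1 on the unit circle is bounded by $e$ on the disc of radius $1+1/(D+1)$. By Bernstein's inequality, its derivative is bounded there by $eD$.

*Propagation of errors.* Let $\xi_s$ be the error of the $s$-th probe. These errors are martingale differences. Unrolling the recurrences expresses every vector in the algorithm as $q_0(H)b+\sum_sq_s(H)\xi_s$, with fixed polynomials $q_s$.

In the absence of errors, Step 1 gives $v_0=\tilde\omega(H)b$. Step 2 gives $u_t+v_{l-1}=E_t(H)v_{l-1}$, and hence $v_l=\tilde h(H)v_{l-1}$, because $\sum_th_t=0$.

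An error made in round $l$ enters $v_l$, and each later $u_t$ of that round, through a polynomial of modulus $O(\delta)$ on $[-F,F]$. It enters the arguments of probes in later rounds with a further factor $E_t\tilde h^j$, where $j\le D$. It enters $v$ with a further factor $\sum_{k\ge l}c_k\tilde h^{k-l}$. These factors are $O(1)$, the second by (5). There are $2(D+1)M/\delta$ probes. Thus, for $v$ and for the argument of every probe,
$$\sum_{s\ge1}\|q_s(H)\|^2=O((D+1)M\delta)=O(\eta^2/C).\tag{7}$$

*Hypotheses of Lemma 6.* We check them by induction over the probes. Each argument $v'$, equal to $u_t$ or $u_t+v_{l-1}$, combines probes from at most two rounds, with coefficients of total modulus $\ell=O(M)$. The mean of $Hv'$ is $(E_t-1)(H)b$ or $(E_t\tilde h^{l-1}x\tilde\omega)(H)b$. Its norm is at most an absolute constant $B_0$, and we take $B=B_0^2+1$.

Admissibility gives $\mathbb E\|H\xi_s\|^2\le2KF^2$ for all earlier probes. By orthogonality and (7), the variance of $Hv'$ is $O(KF^2\eta^2/C)$. This is at most 1 for large $C$, so $\mathbb E\|Hv'\|^2\le B$.

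*The output.* The same calculation bounds $\mathbb E\|H(v-\mathbb Ev)\|^2$. With $\mathbb E\xi_s\xi_s^*\preceq KI$, it also bounds $\operatorname{Cov}(v)$. The mean of $v$ is $(\mathsf c(\tilde h)\tilde\omega)(H)b$. If $D\ge1$, then $|\tilde h-e^{ix}|=O(\zeta)$ on the support of $\omega$. Therefore
$$|\mathsf c(\tilde h)\tilde\omega-\mathsf c(e^{ix})\omega|=O(\zeta F+\zeta D)\le F\eta^2.$$
By (5), $|c_l|\le2$. So $v$ combines probes with coefficients of total modulus $O((D+1)M)$, which gives the weight bound.

The list for $u_t$ grows by appending. Each $v_l$ is assembled once, using suffix sums of the coefficients. The time is therefore dominated by $\tilde O((D+1)^2/\eta^2)$ probes, each costing $\tilde O(F^2)$. ∎

**Proposition 8.** *Let $g$ have type $(T,\sigma)$ with $\sigma\le F$, and let $0<\eta\le\sigma/F$. In time $\tilde O(T^2F^2/\eta^2)$ we can generate $v=(x,z)$ with*
$$\|\mathbb Ev-g(H)b\|\le F\eta^2/\sigma,\qquad\mathbb E\|H(v-\mathbb Ev)\|^2\le F^2\eta^2,\qquad\mathbb ER(x)^2=\tilde O(T^2F^4).$$
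*With refined probes, also $\operatorname{Cov}(v)\preceq\eta^2I$.*

*Proof.* Let $\lambda_j=2^{j-1}\sigma$ for $0\le j\le J$, where $F\le\lambda_J\le2F$. Put $\omega(x)=\chi(x)-\chi(2x)$. On $[-F,F]$,
$$g(x)=g(x)\chi(x/\lambda_0)+\sum_{j=1}^Jg(x)\,\omega(x/\lambda_j).$$
For term $j$ we apply Proposition 7 to $A/\lambda_j$, with norm bound $2F/\lambda_j$.

For $j=0$, take $D=0$, $\mathsf c=1$ and the $O(1)$-smooth window $g(\lambda_0x)\chi(x)$.

For $j\ge1$, apply Lemma 4 with $\delta=1$ to $g(\lambda_jx)\chi(x/2)$. This gives a trigonometric polynomial of degree $D=\tilde O(T\lambda_j)$ that is bounded by 2. It approximates $g(\lambda_jx)$ on the support of $\omega$ to any chosen inverse polynomial accuracy. The Dirichlet kernel has $L^1$ norm $O(\log D)$, so every sum of consecutive terms of this polynomial is $O(\log D)$. After division by this factor, its nonnegative and negative frequency parts both satisfy (5).

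Run each part with accuracy $\eta$ divided by a suitable polylogarithmic factor, and add the rescaled results. Each part takes time $\tilde O((T\lambda_j)^2(F/\lambda_j)^2/\eta^2)$. Its mean squared weight with respect to $A$ is $\tilde O(T^2\lambda_j^2F^2)$. Since $\sigma/2\le\lambda_j\le2F$, the triangle inequality gives all the claims. ∎

### 3.3 Post-processing and proofs of Theorems 1 and 2

The next lemma shows that unbiased errors affect the sampling distribution only to second order.

**Lemma 9.** *Let $\|y\|\ge\nu$, let $x$ be a random list, and put $e=A^*x-y$. Suppose that*
$$\|\mathbb Ee\|\le\epsilon\nu,\qquad\mathbb E\|e\|^2\le\epsilon\nu^2,\qquad\mathbb ER(x)^2\le\bar R^2.$$
*In additional time $\tilde O(1+\bar R^2/(\epsilon\nu^2))$ we can output an index whose law is $O(\epsilon)$-close to $\mathcal P_y$.*

*Proof.* Apply Lemma 5 with $Q\ge\bar R^2/(\epsilon\nu^2)$, and abort at a logarithmic multiple of the expected time. Since $\Pr[\|A^*x\|<\nu/2]\le4\epsilon$, the output law is $O(\epsilon)$-close to $\mathbb E\mathcal P_{y+e}$. (We define $\mathcal P_0$ arbitrarily.)

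Rescale so that $\|y\|=1$, and define the real-linear map
$$\mathcal D(e)_j=2\operatorname{Re}(\bar y_je_j)-2|y_j|^2\operatorname{Re}(y^*e).$$
Then $\|\mathcal D(e)\|_1\le4\|e\|$ and
$$\|\mathcal P_{y+e}-\mathcal P_y-\mathcal D(e)\|_1=O(\|e\|^2).$$
For $\|e\|\le1/2$, this follows by expanding $|y_j+e_j|^2/\|y+e\|^2$. For larger $e$, the left side is at most $2+4\|e\|$. Taking expectations proves the lemma. ∎

*Proof of Theorem 2.* (a) For estimation, apply Proposition 8 to $f$ with refined probes and $\eta=\min\{\epsilon/10,\sigma/F\}$. Output $z(j)$. Its bias and standard deviation are at most $\eta$, so Chebyshev's inequality applies. Aborting at a large constant multiple of the expected time gives a worst-case bound.

For the other tasks, put $g(x)=\sigma f(x)/x$. This function has type $(4T,\sigma/4)$. To see this, use Leibniz's rule for $|x|\ge\sigma$, and $g(x)=\sigma\int_0^1f'(sx)\,ds$ for $|x|\le\sigma$.

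Given $\theta\le1/16$, apply Proposition 8 to $g$ with plain probes and $\eta=\sigma\sqrt\theta/F$. Let $x$ be the first block of $v/\sigma$. Since $Hg(H)b/\sigma=(0,y)$, we obtain in time $\tilde O(W/\theta)$ a list for which $e=A^*x-y$ satisfies
$$\|\mathbb Ee\|\le4\theta,\qquad\mathbb E\|e\|^2\le2\theta,\qquad\mathbb ER(x)^2=\tilde O(W).\tag{8}$$
For approximation, take $\theta=c\epsilon^2$. For sampling, take $\theta=c\epsilon\nu^2$ and apply Lemma 9. Plain probes have exponential time tails, so imposing a worst-case time bound changes the output law by at most $c\epsilon$.

(b) Let $\vartheta(x)=1$ for $|x|\le1$, and $\vartheta(x)=\chi(1+d^2(|x|-1))$ otherwise. On $[-1,1]$ we have $f=f_1+f_2$, where
$$f_1=f\,\chi(2x),\qquad f_2=f\,(1-\chi(2x))\,\vartheta.$$

Apply Bernstein's inequality $k$ times, shrinking the interval by $1/(4k)$ at each end each time. This gives $|f^{(k)}|\le(2d\sqrt k)^k\le(2d)^k(k!)^2$ on $[-3/4,3/4]$. Hence $f_1$ has type $(O(d),\Omega(1/d))$.

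Markov's polynomial inequality and Taylor's formula give $|f^{(k)}(x)|\le ed^{2k}$ for $|x|\le1+d^{-2}$. Hence $f_2/e$ has type $(O(d^2),1/2)$.

Both pieces have $W=O(d^4F^4)$. Add their estimates, or add their lists from (8) before sampling. If $\|A\|\le1/2$, then $f_2$ vanishes on the spectrum and can be omitted. ∎

*Proof of Theorem 1.* Make $f$ constant on each side of $[-F,F]$, so that $|f|\le\Lambda F$. Put $T_j=2^j/F$, and let $J$ be least with $T_J\ge10\Lambda/\epsilon$. By (1), $f$ is within $\epsilon/10$ of
$$f_{T_0}+\sum_{j=1}^J(f_{T_j}-f_{T_{j-1}}),$$
and term $j$ is $O(\Lambda/T_j)$ times an odd $O(T_j)$-smooth function. By Section 2.3, we may take this function to have type $(O(T_j),\sigma_j)$, where $\sigma_j=\Omega(\max\{\sigma_0,1/T_j\})=\Omega(\sigma)$.

Apply (8) to it with $\theta_j=c\,(\epsilon T_j/(\Lambda J))^2$. This takes time
$$\tilde O\big(T_j^2F^4/(\sigma^2\theta_j)\big)=\tilde O\big(\Lambda^2F^4/(\sigma^2\epsilon^2)\big).$$
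The sum $x$ of the rescaled lists satisfies $\mathbb E\|A^*x-y\|^2\le\epsilon^2/10$ and $\mathbb ER(x)^2=\tilde O(\Lambda^2F^4/\sigma^2)$. This solves approximation. One pass over the list computes $(A^*x)_j$, which solves estimation. For sampling, use accuracy $c\epsilon\nu$ and apply Lemma 9. ∎

### 3.4 Lower bounds and proof of Theorem 3

We use two families of real random matrices. In both, $b$ and the magnitudes of all entries are known. Norms and samples, of rows or of columns, therefore reveal nothing, and it suffices to count queries to signs.

Each family has a size parameter $r$, a small parameter $\Delta>0$, and random blocks of $N$ rows. A known diagonal block makes all singular values at least 1, and $A^Tb$ is a known vector of norm at most $\sqrt3$. As $N\to\infty$, the law of large numbers gives
$$A^TA\to3I+\Delta B\quad\text{in probability, where }\|B\|\le4.$$

Each family also has a *profile* $G:[-4,4]\to[-1,1]$. In Lemmas 10 and 11, $f$ is any continuous function with
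$$|f(\sqrt{3+\Delta\lambda})-G(\lambda)|\le10^{-3}\qquad(|\lambda|\le4).\tag{9}$$
Since $y=f(\sqrt{A^TA})(A^TA)^{-1/2}A^Tb$, the vector $y$ converges to a limit $y_\infty$. For $\Delta\le c$,
$$\|y_\infty-G(B)A^Tb/\sqrt3\|\le10^{-2}.\tag{10}$$
We take $N$ so large that $\|y-y_\infty\|$ is negligible, and all promises hold, except with negligible probability. The query bounds do not depend on $N$.

**Lemma 10.** *Let $r\ge2$ be a power of two, let $\Delta,\epsilon\le c$, and put $G(\lambda)=\lambda/5$. On matrices with $\|A\|_F^2=6r$, estimation, approximation and sampling with $\nu=1/10$ require, respectively,*
$$\Omega\Big(\frac r{\Delta^2\epsilon^2}\Big),\qquad\Omega\Big(\frac{r^2}{\Delta^2\epsilon^2}\Big),\qquad\Omega\Big(\frac{r^2}{\Delta^2\epsilon\log(r/\epsilon)}\Big)\quad\text{queries.}$$

*Proof.* Let $X\in\{\pm1\}^{N\times r}$ consist of stacked copies of a Hadamard matrix. For a hidden $w\in\mathbb R^r$ with $\|w\|\le1$, let $Y\in\{\pm1\}^{N\times r}$ have independent entries with $\mathbb EY_{il}=\Delta(Xw)_i/\sqrt r$. With $u=\mathbf 1/\sqrt r$, put
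$$A=\begin{pmatrix}X/\sqrt N&Y/\sqrt N\\\sqrt2I&0\\0&\sqrt2I\end{pmatrix},\quad b=\begin{pmatrix}0\\0\\u\end{pmatrix},\quad\text{so that}\quad B=\begin{pmatrix}0&wu^T\\uw^T&\Delta\|w\|^2(uu^T-I/r)\end{pmatrix}.$$
The span of $(w,0)$ and $(0,u)$ is invariant under $B$. So the first block of $y_\infty$ is exactly $\beta w$ for a scalar $\beta$. If $\|w\|\ge0.9$, then (10) gives $\beta\ge0.15$ and $0.13\le\|y_\infty\|\le1$.

Changing one coordinate of $w$ by $a$ changes each mean by $a\Delta/\sqrt r$ in modulus. The log-likelihood ratio of an answer is then bounded by some $\kappa=O(a\Delta/\sqrt r)$, and has conditional mean $O(\kappa^2)$. The transcripts of $q$ adaptive queries thus have relative entropy $O(q\kappa^2)$.

*Estimation.* Take $w=te_1$. As $t$ goes from 0 to 1, $y_\infty(1)$ goes from 0 to at least $0.15$. Hence two values of $t$ at distance $O(\epsilon)$ give values of $y_\infty(1)$ at least $3\epsilon$ apart. By Pinsker's inequality, distinguishing them requires $q\epsilon^2\Delta^2/r=\Omega(1)$.

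*Approximation.* Take $w_r=0.9$, and $w_i=\pm100\epsilon/\sqrt r$ with independent uniform signs for $i<r$. The first block of $A^Tx$ involves only known entries. If $\|A^Tx-y_\infty\|\le2\epsilon$, this block gives all but a $1/25$ fraction of the signs. The expected fraction of wrong signs is thus below $0.4$. But if $q\epsilon^2\Delta^2/r^2\le c$, Pinsker's inequality shows that each sign is wrong with probability at least $0.45$.

*Sampling.* For a uniformly random $S\subseteq[r-1]$, take $w_r=0.9$ and $w_i=\sqrt{4000\epsilon/r}\,\mathbf 1_{i\in S}$ for $i<r$. Let $\pi_S$ be the output law of a correct sampler, averaged over $Y$. It is $2\epsilon$-close to $\mathcal P_{y_\infty}$, so
$$\sum_{i\in[r-1]\setminus S}\pi_S(i)\le2\epsilon,\qquad\mathbb E_S\sum_{i\in S}\pi_S(i)\ge8\epsilon.$$
Suppose $q\le cr^2/(\Delta^2\epsilon\log(r/\epsilon))$. By Azuma's inequality, the log-likelihood ratio between $S$ and $S\setminus\{i\}$ exceeds 1 with probability at most $\epsilon/r$ under $S$. Hence $\pi_S(i)\le e\,\pi_{S\setminus\{i\}}(i)+\epsilon/r$. Summing over $i\in S$ and averaging over $S$ gives $8\epsilon\le(2e+1)\epsilon$, a contradiction. ∎

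**Lemma 11.** *Let $r\ge1$, $k=\lceil\log_2(1000r)\rceil$ and $L=\log(r/\Delta)$, and suppose $\Delta\le c/L^2$. Let $G$ be an $O(k^2)$-Lipschitz profile with $G(2-2\cos\theta)=\cos((k+2)\theta)$. On matrices with $\|A\|_F^2=O(kr)$, estimation to error $1/2$ requires $\Omega(r^2/(\Delta^2L^3))$ queries.*

Such a profile exists, since on $[0,4]$ it is a rescaled Chebyshev polynomial of degree $k+2$.

*Proof.* The columns form layers $1,\dots,k$ of size $r$, together with two single columns labelled $0$ and $k+1$. Choose a uniform sign $\tau$. Put $s_1=\mathbf 1$ and $s_k=\tau\mathbf 1$, and choose $s_2,\dots,s_{k-1}\in\{\pm1\}^r$ independently and uniformly.

For each *link* $l=1,\dots,k-1$, put $w_l=(s_l,-s_{l+1})$, and draw $N$ independent vectors from $\mathcal N(0,I+\gamma^2w_lw_l^T)$. Their signs, divided by $\sqrt N$, are rows of $A$ supported on layers $l$ and $l+1$. By the arcsine formula, each sign vector has covariance
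$$(1-\varrho)I+\varrho w_lw_l^T,\qquad\varrho=\tfrac2\pi\arcsin\tfrac{\gamma^2}{1+\gamma^2}.$$
Choose $\gamma$ so that $\varrho=\Delta/r$. Then $\gamma^2=\Theta(\Delta/r)$.

Let $\hat s_l$ be $s_l/\sqrt r$ placed on layer $l$, and put $\hat s_0=e_0$ and $\hat s_{k+1}=\tau e_{k+1}$. Add the two known rows $\sqrt\Delta(\hat s_0-\hat s_1)$ and $\tau\sqrt\Delta(\hat s_k-\hat s_{k+1})$. Add a diagonal block that completes the terms $(1-\varrho)I$ to $3I$. Let $b$ select the row of this block that meets column 0. Then $A^Tb=\sqrt3e_0$ and
$$B=\sum_{l=0}^k(\hat s_l-\hat s_{l+1})(\hat s_l-\hat s_{l+1})^T.$$

On the span of the $\hat s_l$, this is the Laplacian of a path with $k+2$ vertices. Its $j$-th eigenvector has entries $\cos(\pi j(l+\frac12)/(k+2))$ and eigenvalue $2-2\cos(\pi j/(k+2))$. Both $G(B)$ and the reversal of the path multiply this eigenvector by $(-1)^j$. Therefore $G(B)e_0=\tau e_{k+1}$.

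By (10), estimating the coordinate of $y$ at column $k+1$ reveals $\tau$. Appendix A shows that $cr^2/(\Delta^2L^3)$ queries reveal $\tau$ with probability at most $0.52$. ∎

*Proof of Theorem 3.* Extend each profile to an $O(k^2)$-Lipschitz function that is bounded by 1 and supported in $[-6,6]$. For Lemma 10, read $k=1$.

(a) The odd function equal to $G((x^2-3)/\Delta)$ for $x\ge0$ is $O(k^2/\Delta)$-Lipschitz and vanishes on $[-3/2,3/2]$. Smoothing it by (1) gives an odd $O(k^2/\Delta)$-smooth function $f$ that satisfies (9) and vanishes on $[-1,1]$. For $\sigma'\ge\sigma$, replace $A$ by $\sigma'A$ and $f$ by $f(\cdot/\sigma')$. The new function has type $(T,\sigma)$ whenever $\Delta\ge Ck^2/(T\sigma')$.

In Lemma 10, take $\sigma'=\max\{\sigma,C'/T\}$ for a large constant $C'$, together with $\Delta=\Theta(1/(T\sigma'))$ and $r=\Theta(F^2/\sigma'^2)$. This gives the lower bounds $\Omega(T^2F^2/\epsilon^2)$, $\Omega(W/\epsilon^2)$ and $\tilde\Omega(W/\epsilon)$.

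In Lemma 11, put $L_0=\log(TF)$ and take
$$\sigma'=\max\{\sigma,C'L_0^4/T\},\qquad\Delta=\Theta(L_0^2/(T\sigma')),\qquad r=\lfloor cF^2/(L_0\sigma'^2)\rfloor.$$
If $r\ge1$, this gives $\tilde\Omega(W)$ for estimation. If $r=0$, then $F/\sigma$ is polylogarithmic, and the bound $\Omega(T^2F^2/\epsilon^2)$ already implies $\tilde\Omega(W)$.

(b) Divide $A$ by $\sqrt{3+5\Delta}$, so that its norm is at most 1 with high probability. The target function is now
$$\operatorname{sgn}(x)\,G\big(((3+5\Delta)x^2-3)/\Delta\big).$$
With $x=\cos\theta$, it vanishes unless $\sin^2\theta\le4\Delta$. It is therefore $O(k^2/\sqrt\Delta)$-Lipschitz in $\theta$. Jackson's theorem gives a polynomial of degree $O(k^2/\sqrt\Delta)$ that approximates it to within $10^{-4}$. Taking the odd part and normalizing gives a bounded odd polynomial that satisfies the rescaled condition (9).

Apply Lemma 10 with $\Delta=\Theta(d^{-2})$ and $r=\Theta(F^2)$. Apply Lemma 11 with $\Delta=\Theta(L_0^4/d^2)$ and $r=\lfloor cF^2/L_0\rfloor$, where $L_0=\log(dF)$. The hypotheses on $d$ and $F$ ensure that $\Delta$ is small enough. The case $r=0$ is handled as in (a).

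(c) A $T$-smooth function is $T$-Lipschitz. Apply (a) with accuracy $\epsilon_0$, with $T=\epsilon_0\Lambda/\epsilon$, and with $\max\{\sigma,1/T\}=O(\sigma)$ in place of $\sigma$. Then multiply the function by $\epsilon/\epsilon_0$. ∎

## Appendix A: Completion of the proof of Lemma 11

Let $q=\lfloor cr^2/(\Delta^2L^3)\rfloor$. We strengthen the algorithm by revealing the Gaussian entry behind each queried sign. We may assume that it is deterministic and never repeats a query. The rows of a link are identically distributed and conditionally independent, so we may also assume that it uses only the first $q$ rows of each link. Note that $2r\gamma^2\le1$.

### A.1 The likelihood

Fix a link, write $w=w_l$, and put $c_a=\gamma^2/(1+a\gamma^2)$. Suppose a row has been read in $a$ positions. Let $U\in\mathbb R^{2r}$ contain the answers, with zeros elsewhere. Up to a factor independent of $w$, the likelihood of this row is $\exp(c_a\langle U,w\rangle^2/2)$. Choosing queries adaptively does not change the likelihood function.

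For the $t$-th query to the link, let $j_t$ be the column and $Y_t$ the answer. Let $a_t$ and $U_t$ describe the row just before the query, and put $S_t=e_{j_t}U_t^T+U_te_{j_t}^T$. We telescope along each row, using $c_a-c_{a+1}=c_ac_{a+1}$ and $w_j^2=1$. The likelihood of the link is then proportional to $\exp(w^TJ_lw/2)$, where
$$J_l=\sum_t\big(c_{a_t+1}Y_tS_t-c_{a_t}c_{a_t+1}U_tU_t^T\big).\tag{11}$$

### A.2 The interactions are small

We use the following case of [Tro11, Theorem 2.3]. Let $X_t$ be predictable symmetric $D\times D$ matrices, and let each $G_t$ be standard normal conditionally on the past. Then
$$\Pr\Big[\Big\|\sum_tG_tX_t\Big\|\ge u\ \text{ and }\ \Big\|\sum_tX_t^2\Big\|\le v\Big]\le2De^{-u^2/(2v)}.\tag{12}$$

**Lemma 12.** *With probability at least $0.99$, every link satisfies $\|J_l\|\le1/100$.*

*Proof.* Condition on the hidden vectors. By adjusting constants, each bound below can be made to fail with probability at most $e^{-CL}$. A union bound then covers all links.

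Write the entries of a link as $\gamma\alpha_iw_j+g_{ij}$, with independent standard normal variables $\alpha_i$ and $g_{ij}$. In the first $q$ rows, all of these are $O(\sqrt L)$. The sum of $g_{ij}w_j$ over the first $a$ queried positions of row $i$ is a martingale with Gaussian increments and variance at most $a$. It is therefore $O(\sqrt{aL})$ for all $i$ and $a$. Since $a\gamma^2\le1$, we obtain
$$\|U_t\|^2=O(La_t),\qquad\langle U_t,w\rangle^2=O(La_t).\tag{13}$$
Each row is queried at most once in column $j$, so
$$\sum_{t:\,j_t=j}a_t\le q\quad\text{for every }j.\tag{14}$$

We next bound $V=\sum_tU_tU_t^T$. For $1\le a<2r$, let $Z_a$ contain the first $a$ answers in each row that is queried more than $a$ times, with zeros elsewhere. Then $V=\sum_aZ_a^TZ_a$, and $Z_a$ has at most $q/a$ nonzero rows.

Fix unit vectors $x\in\mathbb R^q$ and $z\in\mathbb R^{2r}$. The sum of $x_iz_jg_{ij}$ over the first at most $a$ queried positions of every row is a martingale with Gaussian increments and total variance at most 1. It exceeds $u$ with probability at most $e^{-u^2/2}$. Take a union bound over $1/4$-nets for $z$ and for the vectors $x$ with at most $q/a$ nonzero entries. This shows that the $g$-part of $Z_a$ has squared norm $O(L(r+q/a))$. The remaining part has squared Frobenius norm $O(\gamma^2qL)=O(Lq/a)$. Summing over $a$ gives
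$$\|V\|=O(\mathsf V),\qquad\text{where }\mathsf V=L^2(r^2+q).\tag{15}$$

Given the hidden vectors and the previous answers, Gaussian conditioning gives
$$Y_t=c_{a_t}w_{j_t}\langle U_t,w\rangle+\sqrt{1+c_{a_t}}\,G_t,$$
where $G_t$ is standard normal. Substituting this into (11) splits $J_l$ into three parts.

- The terms in $U_tU_t^T$ have total norm $O(\gamma^4\mathsf V)$, by (15).
- The conditional means of the $Y_t$ contribute a symmetric matrix. By Cauchy–Schwarz and (13)–(15), its quadratic form at a unit vector $z$ has modulus at most
$$2\gamma^4\Big(\sum_tz_{j_t}^2\langle U_t,w\rangle^2\Big)^{1/2}\|V\|^{1/2}=O(\gamma^4\mathsf V).$$
- The remainder is $\sum_tG_tX_t$, where $X_t=c_{a_t+1}\sqrt{1+c_{a_t}}\,S_t$. Since $U_t(j_t)=0$, we have $S_t^2=\|U_t\|^2e_{j_t}e_{j_t}^T+U_tU_t^T$. Thus $\|\sum_tX_t^2\|=O(\gamma^4\mathsf V)$ by (13)–(15). By (12), this part has norm $O(\sqrt{\gamma^4\mathsf VL})$.

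Finally, $\gamma^4\mathsf VL=O(L^3\Delta^2+L^3\Delta^2q/r^2)=O(c)$. A small enough $c$ proves the lemma. ∎

### A.3 Decay of correlations

**Lemma 13.** *If $\|J_l\|\le1/100$ for every link, the logarithm of the posterior odds of $\tau$ has modulus at most $10r2^{-k}$.*

*Proof.* Write $J_l+I/100=B_l^2$, with $B_l$ symmetric and $\|B_l\|^2\le1/50$. Since $\|w_l\|$ is constant, the likelihood of link $l$ is proportional to $\mathbb E\exp\langle\psi_l,B_lw_l\rangle$, where $\psi_l\in\mathbb R^{2r}$ is standard Gaussian.

For $2\le l\le k-1$, let $h_l(\psi)$ be the first half of $B_l\psi_l$ minus the second half of $B_{l-1}\psi_{l-1}$. Summing over $s_2,\dots,s_{k-1}$ shows that the likelihood of $\tau$ is proportional to $\mathcal Z(1,\tau)$, where
$$\mathcal Z(\alpha,\beta)=\int\exp\Big(-\tfrac12\|\psi\|^2+\Psi(\psi)+\alpha\langle\mathsf a,\psi_1\rangle+\beta\langle\mathsf b,\psi_{k-1}\rangle\Big)\,d\psi.$$
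Here $\Psi=\sum_{l,j}\log\cosh h_l(\psi)_j$, $\mathsf a=B_1(\mathbf 1,0)$ and $\mathsf b=B_{k-1}(0,-\mathbf 1)$. Both vectors have norm at most $\sqrt r$.

Let $\mathbb E_{\alpha,\beta}$ denote expectation under the normalized integrand. Since $\Psi$ is even, $\mathcal Z(-\alpha,-\beta)=\mathcal Z(\alpha,\beta)$. Hence
$$2\log\frac{\mathcal Z(1,1)}{\mathcal Z(1,-1)}=\int_{-1}^1\big\langle\mathsf b,\ \mathbb E_{1,\beta}\psi_{k-1}-\mathbb E_{-1,\beta}\psi_{k-1}\big\rangle\,d\beta.\tag{16}$$

Fix $\beta$. Run the Langevin diffusions $\psi,\psi'$ for the two measures with $\alpha=\pm1$. Start each in its stationary law, and drive both by the same Brownian motion. Put $d_l=\|\psi_l-\psi'_l\|$ and $d_0=d_k=0$.

We have $\nabla_l\Psi=B_l(\tanh h_l,-\tanh h_{l+1})$, with the convention $h_1=h_k=0$. The Brownian terms cancel in $\psi-\psi'$, and $\tanh$ is 1-Lipschitz. So for almost every time,
$$\dot d_l\le-d_l+\tfrac1{50}(d_{l-1}+2d_l+d_{l+1})+2\sqrt r\,\mathbf 1_{l=1}.$$
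The sum $\Sigma=\sum_l2^ld_l$ therefore satisfies $\dot\Sigma\le-0.91\,\Sigma+4\sqrt r$. Take expectations and let time tend to infinity. By stationarity,
$$\|\mathbb E_{1,\beta}\psi_{k-1}-\mathbb E_{-1,\beta}\psi_{k-1}\|\le5\sqrt r\,2^{1-k}.$$
Substituting this into (16) proves the lemma. ∎

By the choice of $k$, we have $10r2^{-k}\le0.01$. Lemmas 12 and 13 thus show that any guess for $\tau$ is correct with probability at most $0.52$. This completes the proof of Lemma 11. ∎
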